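# The homotopy type of generalized cluster complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** B. Zhu attached a generalized cluster complex to every acyclic valued quiver and every $d\ge1$, and proved that it is pure. We prove that it is homotopy Cohen–Macaulay and determine its homotopy type in all cases. It is a wedge of spheres indexed by the reduced factorizations of the Coxeter element into $d$ elements of finite order. In particular, every acyclic cluster complex of infinite type is contractible. The method also applies to noncrossing partition posets and dual Artin groups of symmetrizable Kac–Moody type.

## 1. Introduction

Let $\Lambda$ be a finite-dimensional hereditary algebra over a field $K$, with $n\ge1$ simple modules, and put $\mathcal H=\operatorname{mod}\Lambda$. This covers the representations of every acyclic valued quiver.

The faces of Zhu's complex $\Delta^d(\mathcal H)$ are the basic rigid objects of the $d$-cluster category $D^b(\mathcal H)/\tau^{-1}[d]$. Equivalently, they are the compatible sets of coloured almost positive real Schur roots. In Dynkin type this is the complex of Fomin and Reading [FR]. Zhu's main theorem says that basic $d$-cluster tilting objects have $n$ summands, so that $\Delta^d(\mathcal H)$ and its positive part $\Delta^d_+(\mathcal H)$ are pure of dimension $n-1$ [Z, Theorem 4.6, Corollary 5.8].

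### Previous results

* **Arbitrary type.** Maximal rigid objects are $d$-cluster tilting, and each codimension-one face lies in exactly $d+1$ facets (Wrålsen [Wr], Zhou–Zhu [ZZ]). Facets are connected by mutations ([ZZ], Buan–Thomas [BT]). For $d=1$ the complex is an abstract polytope (Hubery [Hu]).
* **Finite type.** Both $\Delta^d$ and $\Delta^d_+$ are shellable, and $\Delta^d$ is $(d+1)$-Cohen–Macaulay (Athanasiadis–Tzanaki [AT]; see also [STW]).
* **Affine type, $d=1$.** The complex is contractible (Yan–Zhu [YZ]).

To my knowledge, neither the Cohen–Macaulay property nor the homotopy type was known for general wild quivers, even when $d=1$, or for general affine quivers when $d\ge2$.

### New results

Let $W$ be the Weyl group of $\mathcal H$, let $c$ be its Coxeter element, and let $\ell$ be reflection length. Put
$$\operatorname{Fin}_d(c)=\Big\{(w_1,\dots,w_d)\in W^d:\ w_1\cdots w_d=c,\ \ \sum_k\ell(w_k)=n,\ \text{ each }w_k\text{ has finite order}\Big\}.$$
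A pure $(n-1)$-dimensional complex is *homotopy Cohen–Macaulay* if the link of every face $F$, including $F=\emptyset$, is $(n-|F|-2)$-connected.

**Theorem A.** *For every $\mathcal H$ and every $d\ge1$, the complex $\Delta^d(\mathcal H)$ is homotopy Cohen–Macaulay of dimension $n-1$, and*
$$\Delta^d(\mathcal H)\ \simeq\bigvee_{\operatorname{Fin}_d(c)}S^{n-1}.$$

An empty wedge is a point. Let $L$ be the *nerve* of $W$, that is, the complex of subsets $J\subseteq[n]$ for which the standard parabolic subgroup $W_J$ is finite. Let $\nu$ be the largest size of such a subset.

**Corollary B.** *Suppose $W$ is infinite. There is an integer $d_0$, with $\max(2,n/\nu)\le d_0\le n$, such that $\Delta^d(\mathcal H)$ is contractible for $d<d_0$ and is a wedge of infinitely many $(n-1)$-spheres for $d\ge d_0$. In connected affine type $d_0=2$.*

The positive part behaves differently. Write $c_J$ for the Coxeter element of $W_J$ induced by $c$.

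**Theorem C.**

1. *$\Delta^d_+(\mathcal H)$ is homotopy equivalent to a CW complex with one cell of dimension $|J|-1$ for each nonempty $J\subseteq[n]$ and each element of $\operatorname{Fin}_d(c_J)$.*
2. *The tilting complex $\Delta^1_+(\mathcal H)$ deformation retracts onto a subdivision of $L$. Every nonempty finite complex occurs in this way, up to homotopy.*
3. *For every $d$ there are quivers for which $\Delta^d_+$ is not Cohen–Macaulay, and quivers for which $\Delta^d$ is not $2$-Cohen–Macaulay.*

Part 3 shows that these further finite-type conclusions of [AT] cannot be added to Theorem A. I do not prove shellability in infinite type.

The main lemma has two by-products. Let $[1,c]$ be the noncrossing partition poset, the interval below $c$ in absolute order.

**Theorem D.** *Let $W$ be the Weyl group of any symmetrizable generalized Cartan matrix, and let $c$ be any Coxeter element.*

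1. *The poset $[1,c]$ is homotopy Cohen–Macaulay.*
2. *The natural map from the Artin group of $W$ to the dual Artin group of $(W,c)$ is an isomorphism.*

Part 1 was known, through shellability, in finite type [ABW], affine type [PS] and rank three [DPS]. Part 2 is conjectured for all Coxeter groups. The survey of known cases in [Go] lists finite, affine, rank three, universal and extra-large type. Our proof of part 2 uses the rank three case.

### Method

Section 3 treats the tilting complex by a convexity property of the Euler quadratic form. The open cover used there is a variant of Asai's interval neighbourhoods [As]. He and Le [HL] describe $\tau$-tilting complexes as nerves of such covers.

Section 4 constructs a canonical saturation for sequences of orthogonal subcategories. In Section 5 this decomposes $\Delta^d$ into joins of tilting complexes. The relation $\ll$ used there is a categorical form of an order studied in finite type by Biane and Josuat-Vergès [BJ]. Corollary 4.3 extends their Boolean intervals, as well as Schofield induction [Ri].

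## 2. Preliminaries

Let $E_i$ and $P_i$ be the simple and the indecomposable projective modules, and let $[M]\in\mathbb Z^n$ be the class of $M$. The Euler form is
$$\langle M,N\rangle=\dim_K\operatorname{Hom}(M,N)-\dim_K\operatorname{Ext}^1(M,N).$$
Its quadratic form is
$$q(x)=\sum_i a_ix_i^2-\sum_{i<j}b_{ij}x_ix_j,\qquad a_i>0,\quad b_{ij}\ge0 .$$

A module is *rigid* if it has no self-extensions, *exceptional* if it is also indecomposable, and *sincere* if every simple module is a composition factor of it. We write $\mathcal A^\perp$ for the category of modules $M$ with $\operatorname{Hom}(\mathcal A,M)=0=\operatorname{Ext}^1(\mathcal A,M)$, and define ${}^\perp\mathcal A$ dually.

An *exceptional sequence* is a sequence of exceptional modules with $X_i\in X_j^\perp$ for $i<j$. An *exceptional subcategory* has the form $\operatorname{wide}(X_1,\dots,X_r)$, the closure of such a sequence under kernels, cokernels and extensions. We allow $r=0$.

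We use the following standard facts; see [DR], [HR], and [HK, Theorems 1.1 and 1.2, §4, Appendix].

**(F1)** If $X,Y$ are indecomposable and $\operatorname{Ext}^1(Y,X)=0$, every nonzero map $X\to Y$ is injective or surjective. The summands of a basic rigid module can be ordered into an exceptional sequence, and their classes are linearly independent. Every rigid module is a summand of a tilting module, which is sincere. Exceptional modules are determined by their classes.

**(F2)** The category $\mathcal A=\operatorname{wide}(X_1,\dots,X_r)$ is equivalent to the module category of a hereditary algebra with $r=\operatorname{rk}\mathcal A$ simples. So all our notions apply inside $\mathcal A$. The categories $\mathcal A^\perp$ and ${}^\perp\mathcal A$ are exceptional of rank $n-r$, and the two operations are mutually inverse. The Serre subcategories $\mathcal H_J=\operatorname{wide}(E_j:j\in J)$ are exceptional.

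**(F3)** For exceptional $\mathcal A$, each $M\in D^b(\mathcal H)$ lies in triangles $A\to M\to M'\to$ and $M''\to M\to A'\to$. Here $A,A'$ have cohomology in $\mathcal A$, while $M'$ has cohomology in $\mathcal A^\perp$ and $M''$ in ${}^\perp\mathcal A$.

**(F4)** The classes of exceptional sequences depend only on the Euler form on $\mathbb Z^n$. The map $\mathcal A\mapsto\operatorname{cox}\mathcal A=s_{[X_1]}\cdots s_{[X_r]}$ is a rank-preserving isomorphism from the poset of exceptional subcategories to $[1,c]$. The reduced reflection factorizations of $\operatorname{cox}\mathcal A$ correspond to the exceptional sequences generating $\mathcal A$, and they form one braid group orbit. The Weyl group of $\mathcal A$ embeds in $W$. Every pair $(W,c)$ in Theorem D comes from some $\mathcal H$.

**(F5)** $\mathcal H$ has finite representation type if and only if $q$ is positive definite, if and only if $W$ is finite, if and only if $c$ has finite order [Ho]. In that case all indecomposables are exceptional.

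### The complex in terms of modules

Let $\mathcal F(\mathcal H)$ consist of the objects $V\in D^{\le0}(\mathcal H)$ with $\operatorname{Hom}(V,\mathcal H[j])=0$ for all $j>d$. Its indecomposables are the $X[i]$ with $0\le i<d$ and the $P_i[d]$. They represent the indecomposables of the $d$-cluster category [Z, Proposition 2.2].

Put $F=\tau^{-1}[d]$. For $U,V\in\mathcal F(\mathcal H)$ and $m,k\ge1$ we have $\operatorname{Hom}(U,F^mV[k])=0$. The Serre functor is $F^{-1}[d+1]$. Hence, for $1\le k\le d$, the group $\operatorname{Ext}^k(U,V)$ in the orbit category is
$$\operatorname{Hom}(U,V[k])\oplus D\operatorname{Hom}(V,U[d+1-k]).$$
So the faces of $\Delta^d(\mathcal H)$ are the basic $V\in\mathcal F(\mathcal H)$ that are *presilting*, meaning that $\operatorname{Hom}(V,V[k])=0$ for all $k>0$.

Write $V=\bigoplus_{k=1}^dU_k[k-1]\oplus\bigoplus_{i\in I}P_i[d]$. A face is then a pair $(\mathbf U,I)$ such that:

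* $\mathbf U=(U_1,\dots,U_d)$ consists of basic rigid modules, with $U_k\in U_l^\perp$ for $k<l$;
* $I\subseteq[n]$ is disjoint from the support of $\bigoplus_k U_k$.

The positive part is given by $I=\emptyset$.

The next lemma is a standard consequence of silting reduction (compare [Wr]).

**Lemma 2.1.** *The link of a face with $r$ vertices is isomorphic to $\Delta^d(\mathcal H')$ for some hereditary module category $\mathcal H'$ of rank $n-r$.*

*Proof.* It suffices to treat a vertex. The shift of the orbit category acts on $\Delta^d(\mathcal H)$, so we may assume that the vertex is an exceptional module $X$.

Consider the triangles $X_V\to V\to\pi V\to$ of (F3), where $\pi:D^b(\mathcal H)\to D^b(X^\perp)$ is left adjoint to the inclusion. By [IY, §3], $\pi$ gives a bijection from the objects $V$ with $X\oplus V$ basic presilting to the basic presilting objects of $D^b(X^\perp)$. This bijection respects direct summands. We must show, for such $V$, that $V\in\mathcal F(\mathcal H)$ if and only if $\pi V\in\mathcal F(X^\perp)$.

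The object $X_V$ is a sum of shifts $X[i]$ with $i\ge0$. Thus $V\in D^{\le0}$ if and only if $\pi V\in D^{\le0}$.

The vanishing condition passes from $V$ to $\pi V$ by adjunction. Conversely, assume it for $\pi V$, and let $M\in\mathcal H$ and $j>d$. Then $X_M\in\operatorname{add}(X\oplus X[-1])$, so $\pi M\in D^{\le0}$ and $\operatorname{Hom}(V,X_M[j])=0$. Also $\operatorname{Hom}(V,\pi M[j])=\operatorname{Hom}(\pi V,\pi M[j])=0$. Hence $\operatorname{Hom}(V,M[j])=0$. ∎

## 3. The tilting complex

Let $\Sigma=\Sigma(\mathcal H)=\Delta^1_+(\mathcal H)$ be the complex of basic rigid modules. Let $\partial\Sigma$ be the subcomplex of nonsincere ones. Put
$$C=\mathbb R^n_{\ge0},\qquad \Omega=\{x\in C:q(x)>0\},$$
and let $\partial\Omega$ be the set of points of $\Omega$ with a zero coordinate. There is a continuous map of pairs
$$\iota:(\Sigma,\partial\Sigma)\to(\Omega,\partial\Omega),\qquad \sum t_XX\mapsto\sum t_X[X].$$

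**Proposition 3.1.**

1. *In finite type, $\iota$ followed by normalization is a homeomorphism from $(\Sigma,\partial\Sigma)$ to the standard $(n-1)$-simplex and its boundary.*
2. *In infinite type, the inclusion $\partial\Sigma\to\Sigma$ is a homotopy equivalence.*

Part 1 is classical [RS]. We prove both parts after two lemmas.

**Reduction to characteristic zero.** For an exceptional pair $(X,Y)$, a nonzero map $X\to Y$ is injective or surjective, and either case forces $\operatorname{Ext}^1(X,Y)=0$. So two exceptional modules span an edge of $\Sigma$ exactly when they form an exceptional pair in some order and both Euler products are nonnegative. By (F4), the complex $\Sigma$, labelled by classes, depends only on the Euler form.

The number $e_{ij}=\dim_K\operatorname{Ext}^1(E_i,E_j)$ is divisible by $a_i$ and $a_j$. The same Euler form is therefore realized over $\mathbb C(t)$ by the species with fields $\mathbb C(t^{1/a_i})$ and bimodules $\mathbb C(t^{1/e_{ij}})$ for $e_{ij}\neq0$. For the rest of this section we may assume $\operatorname{char}K=0$.

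For a nonzero module $X$, let $N_X$ be the set of $x\in C$ such that
$$\langle x,X'\rangle>0\ \text{ for all nonzero quotients }X'\text{ of }X,\qquad \langle X'',x\rangle>0\ \text{ for all nonzero submodules }X''\subseteq X.$$
These are finitely many inequalities, so $N_X$ is open in $C$. Note that $N_{X\oplus Y}=N_X\cap N_Y$.

**Lemma 3.2.**

1. *If $N_X\cap N_Y\ne\emptyset$, then $\operatorname{Ext}^1(X,Y)=0$.*
2. *If $x\in N_X$, then the support of $X$ is contained in that of $x$.*
3. *If $X$ is a vertex of the smallest face containing $p\in\Sigma$, then $\iota(p)\in N_X$.*

*Proof.* (1) Let $x\in N_X\cap N_Y$, and suppose $\operatorname{Ext}^1(X,Y)\cong D\operatorname{Hom}(Y,\tau X)$ is nonzero. Then some nonzero quotient $Z$ of $Y$ embeds in $\tau X$. It has no injective summand, so $\langle\tau^{-1}Z,x\rangle=-\langle x,Z\rangle<0$.

On modules, $\tau^{-1}=\operatorname{Ext}^1(D\Lambda,-)$. Since $\operatorname{Hom}(D\Lambda,\tau X)=0$, there is an exact sequence
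$$0\to\operatorname{Hom}(D\Lambda,\tau X/Z)\to\tau^{-1}Z\to\tau^{-1}\tau X.$$
The first term is projective, and the last is a summand of $X$. Thus $\tau^{-1}Z$ is an extension of a submodule of $X$ by a projective. This gives $\langle\tau^{-1}Z,x\rangle\ge0$, a contradiction.

(2) Let $X''$ be the image of a nonzero map $P_i\to X$. Then $\langle X'',E_j\rangle\le0$ for $j\ne i$. So $\langle X'',x\rangle>0$ forces $x_i>0$.

(3) For $Y$ in that face and a nonzero quotient $X'$ of $X$, we have $\operatorname{Ext}^1(Y,X')=0$. Hence $\langle Y,X'\rangle\ge0$, with strict inequality for $Y=X$. Submodules are treated dually. ∎

**Lemma 3.3.** *The sets $N_X$ with $X$ exceptional cover $\Omega$.*

*Proof.* First let $K$ be algebraically closed, so that we may take $\Lambda$ to be a path algebra. Put $|x|=\sum x_i$ and $\mu(x)=q(x)/(2n|x|)$.

Let $x\in\Omega$ be integral. By Kac's canonical decomposition [Ka], there is a module $M=\bigoplus_aM_a$ of class $x$ with $\operatorname{End}M_a=K$ and $\operatorname{Ext}^1(M_a,M_b)=0$ for $a\ne b$. Put $\varepsilon_a=1$ if $M_a$ is rigid, and $\varepsilon_a=0$ otherwise. We claim that
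$$\langle M_a,M_b\rangle\le\varepsilon_a\dim M_b+\varepsilon_b\dim M_a.\tag{1}$$

This is clear if $a=b$ or if $\operatorname{Hom}(M_a,M_b)=0$. Otherwise, suppose $\dim M_a\le\dim M_b$. By (F1), all nonzero maps $M_a\to M_b$ are injective. Evaluation at a nonzero vector then gives $\dim\operatorname{Hom}(M_a,M_b)\le\dim M_b$. Moreover $\operatorname{Ext}^1(M_b,M_a)=0$ surjects onto $\operatorname{Ext}^1(M_a,M_a)$, so $\varepsilon_a=1$. The case $\dim M_a\ge\dim M_b$ is dual. This proves (1).

Summing (1) gives $q(x)\le2|x|\sum_a\varepsilon_a$. The rigid summands lie in at most $n$ isomorphism classes, so one of them, say $X$, has multiplicity at least $\mu(x)$. Since $\operatorname{Ext}^1(M,X)=0=\operatorname{Ext}^1(X,M)$, we obtain
$$\mu(x)\dim X\le|x|,\qquad\langle x,X'\rangle\ge\mu(x),\qquad\langle X'',x\rangle\ge\mu(x)\tag{2}$$
for all nonzero quotients $X'$ and submodules $X''$ of $X$. By homogeneity, an $X$ satisfying (2) exists for every rational $x\in\Omega$.

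Now approximate an arbitrary $x\in\Omega$ by rational points of $\Omega$. The first inequality in (2) bounds the dimensions of the corresponding exceptional modules. By (F1), one module $X$ occurs infinitely often. Passing to the limit in (2) gives $x\in N_X$.

Finally, let $K$ be any field of characteristic zero. Then $\Lambda\otimes_K\bar K$ is hereditary, and extension of scalars is exact and preserves Euler forms. The image $\bar x$ of $x\in\Omega$ lies in $N_{\bar X}$ for some $\bar X$. Define $\bar X$ over a finite Galois extension of $K$, and restrict scalars to get a $\Lambda$-module $X_0$.

The module $X_0\otimes_K\bar K$ is a sum of Galois conjugates of $\bar X$, and $\bar x$ is Galois invariant. So $\bar x\in N_{X_0\otimes\bar K}$, and therefore $x\in N_{X_0}$. Any indecomposable summand $X$ of $X_0$ has $x\in N_X$, and it is exceptional by Lemma 3.2(1). ∎

*Proof of Proposition 3.1.* For $x\in C$, the set $R(x)=\{X\text{ exceptional}:x\in N_X\}$ is a face of $\Sigma$ by Lemma 3.2(1).

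(1) If $\iota(p)$ and $\iota(p')$ are proportional, then $p$ and $p'$ both lie in the face $R(\iota p)$. Linear independence gives $p=p'$.

Among the modules of a given class, one with endomorphism algebra of least dimension has no extensions between complementary summands. In finite type it is therefore rigid. So the normalized image of $\iota$ contains all rational points of the simplex. As $\Sigma$ is compact, the assertion follows.

(2) Choose a locally finite partition of unity $(\varphi_X)$ on $\Omega$ subordinate to the cover in Lemma 3.3. By Lemma 3.2, it defines a continuous map of pairs
$$\varphi:(\Omega,\partial\Omega)\to(\Sigma,\partial\Sigma),\qquad x\mapsto\sum_X\varphi_X(x)X.$$
The points $p$ and $\varphi\iota(p)$ lie in the common face $R(\iota p)$, which is nonsincere if $p\in\partial\Sigma$. So the straight-line homotopy gives $\varphi\iota\simeq\mathrm{id}$ as maps of pairs. It is continuous because on each closed simplex it involves only finitely many vertices.

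Since the type is infinite, there is $z\ne0$ with $q(z)\le0$. Replacing its coordinates by their absolute values, we may assume $z\in C$. For $x\in\Omega$ and $t\in[0,1]$ put
$$\lambda(x)=\min_{z_i>0}\frac{x_i^2}{z_i^2},\qquad h_t(x)_i=\sqrt{x_i^2-t\lambda(x)z_i^2}.$$
Write $h=h_t(x)$ and $s=t\lambda(x)$. Then $x_i^2=h_i^2+sz_i^2$, so $x_ix_j\ge h_ih_j+sz_iz_j$ by Cauchy–Schwarz. As $b_{ij}\ge0$, we get
$$0<q(x)\le q(h)+s\,q(z)\le q(h).$$
Thus $h_t$ is a homotopy of self-maps of $(\Omega,\partial\Omega)$, with $h_0=\mathrm{id}$ and $h_1(\Omega)\subseteq\partial\Omega$.

Consequently the identity of $(\Sigma,\partial\Sigma)$ is homotopic, as a map of pairs, to $\varphi h_1\iota$. This map has image in $\partial\Sigma$, so it is a homotopy inverse of the inclusion. ∎

## 4. Saturation

For exceptional subcategories $\mathcal A\subseteq\mathcal B$, the *Serre closure* of $\mathcal A$ in $\mathcal B$ is the smallest Serre subcategory of the abelian category $\mathcal B$ containing $\mathcal A$. Write $\mathcal A\ll\mathcal B$ if this closure is $\mathcal B$. A rigid module $U\in\mathcal B$ is sincere in $\mathcal B$ exactly when $\operatorname{wide}(U)\ll\mathcal B$.

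A Serre subcategory meets an exceptional subcategory in a Serre subcategory of the latter. Hence:
$$\text{if }\mathcal A\ll\mathcal B\subseteq\mathcal C,\text{ every Serre subcategory of }\mathcal C\text{ containing }\mathcal A\text{ contains }\mathcal B.\tag{3}$$
In particular $\ll$ is transitive.

Let $\psi(\mathcal A)$ be the sum of the $K$-dimensions of the simple objects of $\mathcal A$, viewed as $\Lambda$-modules. Then
$$\mathcal A\ll\mathcal B\ \Rightarrow\ \psi(\mathcal B)\le\psi(\mathcal A),\qquad\quad \mathcal A\subsetneq\mathcal B\text{ Serre}\ \Rightarrow\ \psi(\mathcal A)<\psi(\mathcal B).\tag{4}$$
The first implication holds because each simple of $\mathcal B$ is a composition factor, in $\mathcal B$, of a simple of $\mathcal A$. By (F1), only finitely many exceptional subcategories have $\psi$ below a given bound.

**Lemma 4.1.** *Let $\mathcal A\ll\mathcal B$. If $N\in\mathcal A^\perp$ and $\operatorname{Hom}(\mathcal B,N)=0$, then $N\in\mathcal B^\perp$. The dual statement also holds.*

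*Proof.* The functor $\operatorname{Ext}^1(-,N)$ is exact on $\mathcal B$. Its kernel is a Serre subcategory of $\mathcal B$ containing $\mathcal A$. ∎

Call a sequence $\mathbf A=(\mathcal A_1,\dots,\mathcal A_d)$ of exceptional subcategories *orthogonal* if $\mathcal A_k\subseteq\mathcal A_l^\perp$ for $k<l$. It generates an exceptional subcategory $\operatorname{wide}\mathbf A$ of rank $\sum_k\operatorname{rk}\mathcal A_k$. Call an orthogonal sequence *saturated* if $\operatorname{wide}\mathbf A$ is a Serre subcategory of $\mathcal H$. Put
$$\mathcal M_k(\mathbf A)=\bigcap_{j<k}{}^\perp\mathcal A_j\ \cap\ \bigcap_{j>k}\mathcal A_j^\perp .$$
By (F2) this is exceptional, and comparing ranks gives $\mathcal M_k(\mathbf A)\cap\operatorname{wide}\mathbf A=\mathcal A_k$.

**Proposition 4.2.** *For each orthogonal sequence $\mathbf A$ there is a unique saturated sequence $\mathbf S$ with $\mathcal A_k\ll\mathcal S_k$ for all $k$. Moreover, $\mathcal S_k$ is the Serre closure of $\mathcal A_k$ in $\mathcal M_k(\mathbf A)$, and $\operatorname{wide}\mathbf S$ is the Serre closure of $\operatorname{wide}\mathbf A$ in $\mathcal H$.*

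We call $\mathbf S$ the *saturation* of $\mathbf A$.

*Proof. Uniqueness.* Let $\mathbf S$ be such a sequence. The statement about $\operatorname{wide}\mathbf S$ follows from (3). It remains to show that $\mathcal S_k$ is Serre in $\mathcal M_k(\mathbf A)$.

Let $0\to N\to M\to N'\to0$ be exact in $\mathcal M_k(\mathbf A)$, with $M\in\mathcal S_k$. For $j>k$ we have $\operatorname{Hom}(\mathcal S_j,N)=0$. Lemma 4.1 gives $N\in\mathcal S_j^\perp$, and then $N'\in\mathcal S_j^\perp$. Dually, $N'$ and $N$ lie in ${}^\perp\mathcal S_j$ for $j<k$. Both also lie in the Serre subcategory $\operatorname{wide}\mathbf S$. So they lie in $\mathcal M_k(\mathbf S)\cap\operatorname{wide}\mathbf S=\mathcal S_k$.

*Existence.* Replacing $\mathcal H$ by a Serre subcategory, we may assume $\operatorname{wide}\mathbf A\ll\mathcal H$. Among the orthogonal sequences $\mathbf S$ with $\mathcal A_k\ll\mathcal S_k$ for all $k$, choose one of largest total rank. Each $\mathcal S_k$ is Serre in $\mathcal M_k=\mathcal M_k(\mathbf S)$, since otherwise we could replace it by its Serre closure. Put $\mathcal S=\operatorname{wide}\mathbf S$. We show that $\mathcal S^\perp=0$, so that $\mathcal S=\mathcal H$.

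For $0\le k\le d$ let
$$\mathcal W_k=\bigcap_{j\le k}{}^\perp\mathcal S_j\ \cap\ \bigcap_{j>k}\mathcal S_j^\perp.$$
By descending induction on $k$ we construct modules $C_k\in\mathcal W_k$ with
$$[C_k]\equiv-[\Lambda]\pmod{K_0(\mathcal S)}.$$

Take the triangle $Q\to\Lambda\to A'\to$ of (F3) for $\mathcal S$. The image of $H^0(Q)\to\Lambda$ is projective. It is therefore a summand of $H^0(Q)$, and lies in ${}^\perp\mathcal S$. Since $\mathcal S\ll\mathcal H$, this image is zero. So for all $i\ne1$ we have $H^i(Q)\cong H^{i-1}(A')\in\mathcal S\cap{}^\perp\mathcal S=0$. Take $C_d=H^1(Q)$.

Given $C_k\in\mathcal W_k\subseteq\mathcal M_k$, take the triangle $A\to C_k\to C'\to$ of (F3) for $\mathcal S_k$ inside $\mathcal M_k$. For $i\ne0$, the object $H^i(C')$ embeds in $H^{i+1}(A)$. As $\mathcal S_k$ is Serre in $\mathcal M_k$, it lies in $\mathcal S_k\cap\mathcal S_k^\perp=0$. Take $C_{k-1}=H^0(C')\in\mathcal M_k\cap\mathcal S_k^\perp=\mathcal W_{k-1}$.

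Finally, let $Y$ be an injective cogenerator of $\mathcal W_0=\mathcal S^\perp$. Then
$$0\le\langle C_0,Y\rangle=-\langle\Lambda,Y\rangle=-\dim_KY.$$
Hence $Y=0$. ∎

**Corollary 4.3.** *For exceptional $\mathcal A$, the set $\{\mathcal B:\mathcal A\ll\mathcal B\}$ is a Boolean lattice under inclusion, graded by $\operatorname{rk}\mathcal B-\operatorname{rk}\mathcal A$. Its top element is the Serre closure of $\mathcal A$ in $\mathcal H$.*

*Proof.* By (3) we may assume $\mathcal A\ll\mathcal H$. Let $\mathcal C\subseteq\mathcal A^\perp$ be exceptional, with Serre closure $\bar{\mathcal C}$ in $\mathcal A^\perp$. The saturation of $(\mathcal C,\mathcal A)$ is $(\bar{\mathcal C},{}^\perp\bar{\mathcal C})$. By existence and uniqueness, $\mathcal A\ll{}^\perp\mathcal C$ if and only if $\mathcal C=\bar{\mathcal C}$. So $\mathcal B\mapsto\mathcal B^\perp$ is an order-reversing isomorphism onto the lattice of Serre subcategories of $\mathcal A^\perp$. ∎

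## 5. Proof of Theorem A

Define the *type* of a face $(\mathbf U,I)$ to be the saturation of $(\operatorname{wide}U_1,\dots,\operatorname{wide}U_d)$. For a saturated sequence put $\psi(\mathbf S)=\sum_k\psi(\mathcal S_k)$.

**Lemma 5.1.** *If a face of type $\mathbf S'$ is contained in a face of type $\mathbf S$, then $\mathbf S'=\mathbf S$ or $\psi(\mathbf S')<\psi(\mathbf S)$.*

*Proof.* The type does not depend on $I$, so it suffices to delete one summand from one $U_j$. This does not change the category $\mathcal M_j$. By Proposition 4.2, $\mathcal S_j'$ is then a Serre subcategory of $\mathcal S_j$. If $\mathcal S'_j=\mathcal S_j$, uniqueness of the saturation gives $\mathbf S'=\mathbf S$.

Otherwise $\psi(\mathcal S_j')<\psi(\mathcal S_j)$. For $k\ne j$, the module $U_k$ is unchanged and $\mathcal M_k$ can only grow. So $\mathcal S_k\subseteq\mathcal S_k'$ by (3). Since $U_k$ is sincere in $\mathcal S'_k$, we have $\mathcal S_k\ll\mathcal S'_k$. Now (4) gives $\psi(\mathcal S_k')\le\psi(\mathcal S_k)$. ∎

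List the saturated sequences as $\mathbf S^0,\mathbf S^1,\dots$ with $\psi$ nondecreasing. By Lemma 5.1, the faces of types $\mathbf S^0,\dots,\mathbf S^m$ form a subcomplex $\Delta_m$. The first sequence is zero, so $\Delta_0$ is the simplex with vertices $P_1[d],\dots,P_n[d]$.

Let $m\ge1$ and $\mathbf S=\mathbf S^m$, with $\operatorname{wide}\mathbf S=\mathcal H_J$. Consider the simplicial join
$$B=\Sigma(\mathcal S_1)*\dots*\Sigma(\mathcal S_d)\subseteq\Delta^d_+(\mathcal H),$$
where the $k$-th factor supplies $U_k$ and factors with $\mathcal S_k=0$ are omitted. Let $\partial B$ consist of the faces in which some $U_k$ is not sincere in $\mathcal S_k$. Let $\sigma$ be the simplex on $\{P_i[d]:i\notin J\}$.

By Proposition 4.2, the faces of type $\mathbf S$ are exactly the faces of $B*\sigma$ outside $\partial B*\sigma$. Every face of $\partial B*\sigma$ lies in a face of type $\mathbf S$, obtained by completing each $U_k$ to a tilting object of $\mathcal S_k$. So it belongs to $\Delta_{m-1}$ by Lemma 5.1. Thus
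$$\Delta_m=\Delta_{m-1}\cup(B*\sigma),\qquad\Delta_{m-1}\cap(B*\sigma)=\partial B*\sigma.\tag{5}$$
There are three cases.

**Case 1: $J\ne[n]$.** Both $B*\sigma$ and $\partial B*\sigma$ are cones. So $\Delta_{m-1}\to\Delta_m$ is a homotopy equivalence.

**Case 2: $J=[n]$ and some $\mathcal S_k$ has infinite type.** Put $T=\Sigma(\mathcal S_k)$. If it is the only factor, then $\partial B\to B$ is a homotopy equivalence by Proposition 3.1(2).

Otherwise write $B=T*R$, so that $\partial B=(\partial T*R)\cup(T*\partial R)$. By Proposition 3.1(2), the inclusions $\partial T*R\to T*R$ and $\partial T*\partial R\to T*\partial R$ are homotopy equivalences. The second shows that $\partial T*R\to\partial B$ is one too. Again $\partial B\to B$ is a homotopy equivalence, and hence so is $\Delta_{m-1}\to\Delta_m$.

**Case 3: $J=[n]$ and every $\mathcal S_k$ has finite type.** By Proposition 3.1(1), $(B,\partial B)$ is an $(n-1)$-ball with its boundary. So $\Delta_m$ arises from $\Delta_{m-1}$ by attaching one $(n-1)$-cell.

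By induction every $\Delta_m$ is $(n-2)$-connected, and each occurrence of Case 3 adds one direct summand $\mathbb Z$ to $\widetilde H_{n-1}$. The union $\Delta^d(\mathcal H)$ is therefore $(n-2)$-connected. By (5) it is pure of dimension $n-1$. Hence it is homotopy equivalent to a wedge of $(n-1)$-spheres, one for each sequence in Case 3.

Orthogonal sequences generating $\mathcal H$ correspond bijectively to the multichains $\operatorname{wide}(\mathcal S_1,\dots,\mathcal S_k)$, $1\le k\le d$, ending in $\mathcal H$. By (F4), the rule $w_k=\operatorname{cox}\mathcal S_k$ identifies them with the length-additive factorizations $c=w_1\cdots w_d$. By (F4) and (F5), Case 3 corresponds to $\operatorname{Fin}_d(c)$. This gives the homotopy type.

Finally, Lemma 2.1 and the result just proved show that the link of a face with $r$ vertices is $(n-r-2)$-connected. ∎

## 6. Proofs of Corollary B and Theorem C

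*Proof of Corollary B.* Let $d_0$ be the least $d$ with $\operatorname{Fin}_d(c)\ne\emptyset$. Adding identity factors shows that $\operatorname{Fin}_d(c)\neq\emptyset$ for all $d\ge d_0$. The factorization $c=s_1\cdots s_n$ gives $d_0\le n$, and (F5) gives $d_0\ge2$. In connected affine type, $c=s_1\cdot(s_2\cdots s_n)$ gives $d_0=2$.

By Tits' theorem, an element of finite order is conjugate into a finite $W_J$. It therefore has reflection length at most $\nu$. Hence $n\le d_0\nu$.

Suppose $\operatorname{Fin}_d(c)$ were finite and nonempty. Conjugation by $c$ permutes it, so some power $c^m$ with $m>0$ commutes with all entries $w_k=\operatorname{cox}\mathcal S_k$ of one of its elements. Then $c^m$ preserves each space $\operatorname{im}(w_k-1)=K_0(\mathcal S_k)\otimes\mathbb R$. On this space it preserves a lattice and the positive definite form $q$, so it has finite order there. These spaces span $\mathbb R^n$. Thus $c$ has finite order, contradicting (F5). ∎

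*Proof of Theorem C.* (1) Restrict the filtration (5) to $\Delta^d_+$, which amounts to omitting $\sigma$. The arguments of Cases 2 and 3 then apply for every nonempty $J$. Each step is either a homotopy equivalence or the attachment of a cell of dimension $|J|-1$, and the latter steps are indexed as stated.

(2) By Proposition 3.1(1), the union of the $\Sigma(\mathcal H_J)$ with $J\in L$ is a subdivision of $L$. Attach the remaining $\Sigma(\mathcal H_J)$ in order of increasing $|J|$. Each is attached along $\partial\Sigma(\mathcal H_J)$, onto which it deformation retracts by Proposition 3.1(2).

Given a flag complex on $[n]$, draw two arrows $i\to j$ for each non-edge $i<j$. The nerve for this quiver is the given complex. Barycentric subdivisions are flag, so every nonempty finite homotopy type occurs.

(3) Take $n=d+1$, with two arrows $i\to j$ for all $i<j$. Then $\nu=1$, so $\Delta=\Delta^d(\mathcal H)$ is contractible.

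The link of a vertex is a generalized cluster complex of rank $d$. By Theorem A it has $\widetilde H_{n-2}\ne0$. By Mayer–Vietoris, deleting that vertex from $\Delta$ leaves a complex with $\widetilde H_{n-2}\ne0$. So $\Delta$ is not $2$-Cohen–Macaulay.

Now filter the augmented chain complex of $\Delta$ by $|I|$. The subquotients are sums of the augmented chain complexes of the $\Delta^d_+(\mathcal H_{[n]\setminus I})$, shifted by $|I|$. Suppose all these positive parts were Cohen–Macaulay. Then every subquotient would have homology only in degree $n-1$, and $I=[n]$ would contribute $\mathbb Z$. This would give $\widetilde H_{n-1}(\Delta)\ne0$, a contradiction. ∎

## 7. Proof of Theorem D

### Part 1

We identify $[1,c]$ with the poset of exceptional subcategories. An interval $[u,v]$ is isomorphic to $[1,u^{-1}v]$. So it suffices to prove that the open interval $(0,\mathcal E)$ is $(r-3)$-connected whenever $\operatorname{rk}\mathcal E=r\ge1$.

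Enumerate all exceptional subcategories by increasing $\psi$, breaking ties by decreasing rank and then arbitrarily. Call this order $\prec$. By (4), for $\mathcal A\subsetneq\mathcal B$ we have $\mathcal B\prec\mathcal A$ if $\mathcal A\ll\mathcal B$, and $\mathcal A\prec\mathcal B$ if $\mathcal A$ is Serre in $\mathcal B$. We prove the following by induction on $r$.

*If $Z$ is an initial segment of $\prec$, possibly everything, that contains all proper Serre subcategories of $\mathcal E$, then $Z\cap(0,\mathcal E)$ is $(r-3)$-connected.*

This is vacuous for $r=1$. In general, start with the nonzero proper Serre subcategories of $\mathcal E$, which form an $(r-2)$-sphere. Add the other elements in the order $\prec$. When $\mathcal A$ of rank $s$ is added, its link is the join of a lower and an upper part.

A Serre subcategory of $\mathcal E$ contained in $\mathcal A$ is Serre in $\mathcal A$, and so precedes it. The lower part is therefore $\{\mathcal B:\mathcal B\prec\mathcal A\}\cap(0,\mathcal A)$. By induction it is $(s-3)$-connected.

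An element $\mathcal B$ of the upper part either precedes $\mathcal A$ or is Serre in $\mathcal E$. In both cases $\mathcal A$ is not Serre in $\mathcal B$. Send $\mathcal B$ to the Serre closure of $\mathcal A$ in $\mathcal B$. By (3) this map is order-preserving, and it moves elements downwards. So it is a deformation retraction of the upper part onto
$$\{\mathcal B:\mathcal A\ll\mathcal B\subseteq\mathcal E\}\setminus\{\mathcal A,\mathcal E\}.$$
By Corollary 4.3, this is an $(r-s-2)$-sphere if $\mathcal A\ll\mathcal E$, and it has a greatest element otherwise.

The whole link is thus $(r-4)$-connected. Coning it off preserves $(r-3)$-connectedness. ∎

### Part 2

The dual Artin group is generated by the reflections in $[1,c]$. Its relations equate any two reduced factorizations of an element of $[1,c]$. By (F4), the dual Artin group $G(\mathcal A)$ of an exceptional subcategory $\mathcal A$ has the following presentation. There is a generator $g_X$ for each exceptional $X\in\mathcal A$, and a relation $g_Xg_Y=g_{X'}g_{Y'}$ for any two exceptional pairs generating the same subcategory.

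Let $\operatorname{Art}(\mathcal A)$ be the Artin group, with generators $\sigma_S$ indexed by the simples of $\mathcal A$. The relation between $\sigma_S$ and $\sigma_{S'}$ depends only on the modules $S,S'$. The natural map
$$\operatorname{Art}(\mathcal A)\to G(\mathcal A),\qquad\sigma_S\mapsto g_S,$$
is surjective by braid transitivity. It is an isomorphism when $\operatorname{rk}\mathcal A\le3$ [Be, MS, DPS]. We construct a left inverse for $\mathcal A=\mathcal H$.

Define $a_X\in\operatorname{Art}(\mathcal H)$ by recursion on $\dim_KX$. If $X$ is simple, put $a_X=\sigma_X$. Otherwise, Corollary 4.3 lets us choose $\mathcal A_X$ of rank two in which $X$ is sincere. Its simples $S,S'$ are smaller than $X$. Write $g_X$ as a word in $g_S,g_{S'}$ in $G(\mathcal A_X)$, and let $a_X$ be the same word in $a_S,a_{S'}$.

Call $\mathcal A$ of rank two or three *good* if the elements $a_S$, for $S$ simple in $\mathcal A$, satisfy the Artin relations of $\mathcal A$. By the result in rank at most three, this means that there is a homomorphism $f_{\mathcal A}:G(\mathcal A)\to\operatorname{Art}(\mathcal H)$ with $g_S\mapsto a_S$ for these $S$. It is unique. We prove by induction on $N$:

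* **(a)** Every $\mathcal A$ of rank two with $\psi(\mathcal A)\le N$ is good.
* **(b)** If an exceptional $X$ with $\dim_KX\le N$ is sincere in $\mathcal A$ of rank two, then $f_{\mathcal A}(g_X)=a_X$.

In (b) we have $\psi(\mathcal A)\le N$ by (4), so (a) provides $f_{\mathcal A}$. Both statements are vacuous for $N=0$. Assume them for $N-1$.

Let $\mathcal B$ have rank three and $\psi(\mathcal B)\le N$. It is good, by (a) for its Serre subcategories of rank two. We claim that $f_{\mathcal B}(g_Y)=a_Y$ for all exceptional $Y\in\mathcal B$ with $\dim_KY<N$.

This holds by definition if $Y$ is simple in $\mathcal B$. Otherwise $Y$ is sincere in some $\mathcal A\subset\mathcal B$ of rank two. By induction on $\dim_KY$, the map $f_{\mathcal A}$ and the composite $G(\mathcal A)\to G(\mathcal B)\to\operatorname{Art}(\mathcal H)$ agree on the two simples of $\mathcal A$. So they are equal, and (b) proves the claim.

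The simples of a rank two category with $\psi\le N$ have dimension less than $N$. The claim therefore gives:

* **(c)** If $\mathcal A\subset\mathcal B$ have ranks two and three and $\psi(\mathcal A),\psi(\mathcal B)\le N$, then $\mathcal A$ is good and $f_{\mathcal A}$ is induced by $f_{\mathcal B}$.

Now we prove (a) for $N$. If $\mathcal A$ is Serre in $\mathcal H$, it is good by the definition of $\operatorname{Art}(\mathcal H)$. Otherwise Corollary 4.3 gives $\mathcal B$ of rank three with $\mathcal A\ll\mathcal B$. Then (4) and (c) apply.

For (b), the case $\mathcal A=\mathcal A_X$ is the definition of $a_X$. Otherwise $\mathcal A$ and $\mathcal A_X$ are distinct atoms of the Boolean lattice of Corollary 4.3 for $\operatorname{wide}(X)$. They lie in a common $\mathcal B$ of rank three in which $X$ is sincere. Then $\psi(\mathcal B)\le N$, and (c) gives
$$f_{\mathcal A}(g_X)=f_{\mathcal B}(g_X)=f_{\mathcal A_X}(g_X)=a_X.$$
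This completes the induction.

In a category $\mathcal A$ of rank two, every exceptional object is simple or sincere. So $f_{\mathcal A}(g_X)=a_X$ for all exceptional $X\in\mathcal A$. Each defining relation of $G(\mathcal H)$ lies in such a category. Hence $g_X\mapsto a_X$ is a homomorphism, and it is the required left inverse. ∎
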